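\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainresult}{Main result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\uM}{u_{\cM}}
\newcommand{\uMn}{u_{\cM,n}}
\newcommand{\rip}[2]{\operatorname{RIP}_{#1}(#2)}
\newcommand{\tr}{\operatorname{tr}}

\title{Sharp convergence bounds for empirical nonlinear least-squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

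\begin{document}

\begin{abstract}
We study weighted least-squares approximation from $n$ random samples in an arbitrary model class. Eigel, Schneider and Trunschke proved quasi-optimality with a factor larger than $3$, at a cost that is quadratic in a variation constant $K$ and proportional to a metric entropy. We obtain the factor $1+\varepsilon$ from $\mathcal{O}(\varepsilon^{-2}(Q\ln(eK)+K))$ scalar samples, for every square-integrable target. Here $Q$ is the largest expected quadratic variation, in the weighted uniform norm, of a martingale that ends in the normalized class of differences. The bound is optimal in the worst case. It rests on a restricted isometry estimate that is also new for classical model classes. For $s$-sparse expansions in a bounded orthonormal system of size $N$, distortion $\delta$ is reached with $\mathcal{O}(\delta^{-2}s\ln(es)\ln(eN/s))$ samples. For Pauli measurements of $d\times d$ matrices of rank $r$, it is reached with $\mathcal{O}(\delta^{-2}rd\ln(d)\ln(ed/r))$ samples. We prove matching lower bounds for the Walsh and Pauli systems.
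\end{abstract}

\maketitle

\section{Introduction, Scope, Contributions}\label{sec:intro}

Suppose that an unknown element $u$ of a real vector space $\cV$ is to be approximated in a \emph{model class} $\cM\subseteq\cV$, which need not be linear or convex. Observations are given by linear maps $L_y:\cV\to\R^\ell$ that depend measurably on a point $y$ of a probability space $(Y,\rho)$. Real point values correspond to $\ell=1$ and complex ones to $\ell=2$. With $|\cdot|$ denoting the Euclidean norm, we put $|v|_y:=|L_yv|$ and assume that
\[
\|v\|:=\Big(\int_Y|v|_y^2\,\mathrm{d}\rho(y)\Big)^{1/2}
\]
is a norm on $\cV$. Fix a \emph{weight function} $w>0$ with $\int_Yw^{-1}\,\mathrm{d}\rho=1$, draw $y_1,\dots,y_n$ independently from $w^{-1}\rho$, and set
\[
\|v\|_n^2:=\frac1n\sum_{i=1}^nw(y_i)|v|_{y_i}^2,
\qquad
\|v\|_{w,\infty}^2:=\operatorname*{ess\,sup}_{y\in Y}\,w(y)|v|_y^2 .
\]
The question is how large $n$ must be for an empirical best approximation $\uMn$ to be almost as accurate as a best approximation $\uM$, where
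\[
\uM\in\operatorname*{arg\,min}_{v\in\cM}\|u-v\|,
\qquad
\uMn\in\operatorname*{arg\,min}_{v\in\cM}\|u-v\|_n .
\]

Eigel, Schneider and Trunschke~\cite{EST} answer it in terms of the \emph{normalization} and the \emph{variation constant}
\[
U(A):=\{v/\|v\|:v\in A\setminus\{0\}\},
\qquad
K(B):=\sup_{v\in B}\|v\|_{w,\infty}^2 .
\]
Let $K:=K(U(\{\uM\}-\cM))$ and $\tilde K:=\max\{K,K(U(\{u-\uM\}))\}$. Their main result is the estimate
\begin{equation}\label{eq:old}
\|u-\uMn\|\le\Big(1+2\sqrt{\tfrac{1+\delta}{1-\delta}}\Big)\|u-\uM\|,
\end{equation}
which holds with probability $1-p$ once $n\gtrsim\delta^{-2}\tilde K^2\ln(2\nu/p)$. Here $\nu$ is a covering number of $U(\{\uM\}-\cM)$.

We replace the covering number by a martingale analogue of $K$, the \emph{quadratic variation constant} $Q$ of Definition~\ref{def:Q}. Throughout, $C$ and $c$ are positive absolute constants that may change from line to line.

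\begin{mainresult}
Let $Q:=Q(U(\{\uM\}-\cM))$ and $\varepsilon,p\in(0,1)$. If
\[
n\ge C\varepsilon^{-2}\Big((\ell+\ln K)\,Q+\min\big\{\tilde K\ln(2/p),\,K/p\big\}\Big),
\]
then with probability at least $1-p$
\[
\|u-\uM\|\le\|u-\uMn\|\le(1+\varepsilon)\|u-\uM\| .
\]
For $\ell=1$ the term $\varepsilon^{-2}(1+\ln K)Q$ is optimal in the worst case.
\end{mainresult}

This combines Theorems~\ref{thm:error} and~\ref{thm:lower}. In contrast to~\eqref{eq:old}, the factor tends to $1$, the failure probability decays like $\exp(-cn\varepsilon^2/\tilde K)$ instead of $\exp(-cn\delta^2/\tilde K^2)$, and the residual $u-\uM$ may be unbounded. The principal gain lies in the term $(\ell+\ln K)Q$. We show that $Q=K$ for linear spaces, and that for sparse vectors and low-rank matrices $Q$ exceeds the usual bound for $K$ by at most one logarithm. As a consequence, a single general theorem gives the optimal sample size for all three classes. For the last two it improves on the specialized results.

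\subsection{Structure}
Section~\ref{sec:related} recalls the restricted isometry property and the known bounds for it. The general theorems are in Section~\ref{sec:main}. Section~\ref{sec:examples} applies them to linear spaces, sparse functions and low-rank matrices. Seminorms that are not Euclidean are treated in Section~\ref{sec:seminorm}, and Section~\ref{sec:discussion} lists what remains open. The central probabilistic estimate is proved in Appendix~\ref{app:rademacher} and the lower bounds in Appendices~\ref{app:lower} and~\ref{app:sudakov}.

\subsection{Related work}\label{sec:related}
Error bounds for least squares are usually derived from the \emph{restricted isometry property}
\[
\rip{A}{\delta}\quad:\Leftrightarrow\quad(1-\delta)\|v\|^2\le\|v\|_n^2\le(1+\delta)\|v\|^2\quad\text{for all }v\in A .
\]
For a linear space of dimension $m$ it holds with $n\sim\delta^{-2}K\ln(2m)$ samples, see Rudelson~\cite{Rud} and Cohen and Migliorati~\cite{CM}. For general classes, Adcock, Cardenas and Dexter~\cite{ACD} reduced the requirement of~\cite{EST} to the product of a variation constant and a squared entropy integral. They obtain quasi-optimality up to a constant factor, in expectation, for a truncated estimator. Remark~\ref{rmk:entropy} compares the two approaches. For unit balls of uniformly convex norms, Gu\'edon, Mendelson, Pajor and Tomczak-Jaegermann~\cite{GMPT} proved an estimate with a single factor $\ln n$; see~\cite{DKM} for recent results of this kind. In~\cite{GMPT} the convexity constant enters with a high power. Our applications depend on the fact that $Q$ enters linearly.

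Sparse expansions in bounded orthonormal systems have received the most attention. Following~\cite{RV,Bou}, Haviv and Regev~\cite{HR} and Brugiapaglia, Dirksen, Jung and Rauhut~\cite{BDJR} reached $n\sim\delta^{-2}s\ln^2(s/\delta)\ln N$, up to powers of $\ln(1/\delta)$. Recently, Burstein, Iosevich and Krause~\cite{BIK} proved that
\begin{equation}\label{eq:BIK}
n\sim\delta^{-5}s\ln(2s/\delta)\ln(2eN/s)
\end{equation}
random rows of a real or complex Hadamard matrix suffice. For fixed $\delta$ this matches the lower bound of B\l asiok et al.~\cite{BLLMR} for the Walsh system. The authors of~\cite{BIK} remark that $\delta^{-5}$ can be lowered to $\delta^{-2}\ln(2/\delta)$, and they leave the sharp dependence on $\delta$ open. Theorem~\ref{thm:sparse} determines it for independent samples, and its upper bound holds for every bounded orthonormal system. For Pauli measurements of matrices of rank $r$, the best bound known to us is Liu's $n\sim\delta^{-2}rd\ln^6d$~\cite{Liu}. Theorem~\ref{thm:rank} gives the exact order.

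Several ideas in our proofs come from earlier work. Treating each sample at the scale of its own magnitude goes back to~\cite{Bou,HR}. Paying for all scales from one budget is the key idea of~\cite{BIK}, where the budget is a relative entropy on the $\ell^1$-ball. The constant $Q$ is a version, for sets, of Pisier's martingale cotype~\cite{Pis}, and Lemma~\ref{lem:rademacher}(a) is the martingale form of a known bound for linear classes~\cite{KST}. Decompositions of a measure into concentrated pieces at a controlled cost in entropy appear in~\cite{Aus,Eld}, and information-theoretic bounds for a selected maximum in~\cite{RZ}. The splitting of the excess error into a quadratic and a multiplier term is standard~\cite{Men}. What is new is the sub-Gaussian decomposition of Lemma~\ref{lem:localize}, whose cost is $Q$, and its combination with the stopping argument of Lemma~\ref{lem:stopped}, which avoids every logarithm of $\delta$ and $n$.

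\section{Main Result}\label{sec:main}

To avoid questions of measurability, we assume that every set $U(A)$ below is nonempty and has a countable subset such that each element of $U(A)$ is the limit of a sequence from this subset, in all seminorms $|\cdot|_y$ at once. The latter is automatic in finite dimensions. All suprema are then countable. Note that $K(U(A))\ge1$.

\begin{definition}[Quadratic Variation Constant]\label{def:Q}
For $B\subseteq\cV$ let
\[
Q(B):=\sup\ \sum_{t\ge1}\E\,\big\|\E[v\mid\cH_t]-\E[v\mid\cH_{t-1}]\big\|_{w,\infty}^2 .
\]
The supremum is taken over all finite probability spaces, all finite filtrations $\cH_0\subseteq\cH_1\subseteq\cdots$ on them and all random elements $v$ with values in $B$. For $T\subseteq(\R^\ell)^n$ we define $Q(T)$ in the same way, using the norm $\|x\|_\infty:=\max_i|x_i|$.
\end{definition}

To compare $Q$ with earlier measures of complexity, let $\nu(B,r)$ be the least number of closed $\|\cdot\|_{w,\infty}$-balls of radius $r$ that cover $B$, and let $J(B):=\int_0^\infty\sqrt{\ln\nu(B,r)}\,\mathrm{d}r$.

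\begin{lemma}\label{lem:Q}
The constant $Q$ is monotone and translation invariant, and $K(B)\le Q(B)$ if $B=-B$. Moreover,
\[
\sqrt{Q(B+B')}\le\sqrt{Q(B)}+\sqrt{Q(B')}
\qquad\text{and}\qquad
Q(B)\le144\,J(B)^2 .
\]
\end{lemma}
\begin{proof}
The first two claims are immediate. For the third, multiply a fixed element of $B$ by a random sign. For a fixed filtration, the square root of the sum in Definition~\ref{def:Q} is a seminorm in $v$. This gives subadditivity.

Suppose that $v$ takes at most $M$ values, each of norm at most $R$, and let $\pi_t$ be its conditional law given $\cH_t$. The $t$-th increment has norm at most $R\|\pi_t-\pi_{t-1}\|_1$. By Pinsker's inequality,
\[
\E\|\pi_t-\pi_{t-1}\|_1^2\le2\big(H(v\mid\cH_{t-1})-H(v\mid\cH_t)\big),
\]
where $H$ is the Shannon entropy. The sum in Definition~\ref{def:Q} is therefore at most $2R^2\ln M$.

Now let $J(B)<\infty$ and $r_k:=2^{-k}\operatorname{diam}(B)$. Let $v^0\in B$ be constant. For $k\ge1$ let $v^k$ be a centre of a minimal $r_k$-covering within distance $r_k$ of $v$. Then $v^k-v^{k-1}$ takes at most $\nu(B,r_k)^2$ values, each of norm at most $3r_k$, and $v^k\to v$ uniformly. Hence $\sqrt{Q(B)}\le\sum_{k\ge1}6r_k\sqrt{\ln\nu(B,r_k)}\le12J(B)$.
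\end{proof}

The next lemma is the core of the paper. Its proof is given in Appendix~\ref{app:rademacher}.

\begin{lemma}\label{lem:rademacher}
Let $T\subseteq(\R^\ell)^n$ be finite and let $\xi_1,\dots,\xi_n$ be independent uniform signs.
\begin{itemize}
\item[(a)] For all $a_1,\dots,a_n\in\R^\ell$,
\[
\E\max_{x\in T}\sum_{i=1}^n\xi_i\langle a_i,x_i\rangle\le\Big(Q(T)\sum_{i=1}^n|a_i|^2\Big)^{1/2}.
\]
\item[(b)] If $K\ge1$ and every $x\in T$ satisfies $\|x\|_\infty^2\le K$ and $\sum_i|x_i|^2\le R^2$, then
\[
\E\max_{x\in T}\sum_{i=1}^n\xi_i|x_i|^2\le C\sqrt{(\ell+\ln K)\,Q(T)\,(n+R^2)} .
\]
\end{itemize}
\end{lemma}

We apply it to the sampled sets
\[
T_B:=\big\{\big(\sqrt{w(y_i)}\,L_{y_i}v\big)_{i=1}^n:v\in B\big\}
\]
for finite $B$ with $K(B)<\infty$. Outside one null set, $\sqrt{w(y)}|v|_y\le\|v\|_{w,\infty}$ holds for all $v$ in the finite-dimensional span of $B$. Thus $Q(T_B)\le Q(B)$ almost surely.

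We also use the following consequence of Bousquet's form of Talagrand's inequality~\cite[Theorem~12.5]{BLM}. Let $Z=\sup_g\frac1n\sum_ig(y_i)$, where $g$ ranges over a countable family with $\E g(y_1)=0$, $\E g(y_1)^2\le\varsigma^2$ and $|g|\le b$. Then for $t>0$
\begin{equation}\label{eq:bousquet}
\PP\Big[Z>2\E Z+\varsigma\sqrt{2t/n}+2bt/n\Big]\le e^{-t}.
\end{equation}

By homogeneity, $\rip{A}{\delta}$ holds if and only if the \emph{quadrature error}
\[
\cE_{U(A)}:=\sup_{v\in U(A)}\big|\|v\|_n^2-1\big|
\]
is at most $\delta$.

\begin{theorem}\label{thm:rip}
Let $A\subseteq\cV$ be such that $K=K(U(A))$ and $Q=Q(U(A))$ are finite, and put $\Gamma:=(\ell+\ln K)Q$. For every $t>0$, with probability at least $1-2e^{-t}$,
\[
\cE_{U(A)}\le C\bigg(\sqrt{\frac{\Gamma+Kt}{n}}+\frac{\Gamma+Kt}{n}\bigg).
\]
The same bound with $t=1$ holds for $\E\,\cE_{U(A)}$.
\end{theorem}
\begin{proof}
For finite $B\subseteq U(A)$ let $Z_\pm:=\max_{v\in B}\pm(\|v\|_n^2-1)$. We symmetrize and apply Lemma~\ref{lem:rademacher}(b) conditionally on the samples, with $R^2=n(1+Z_+)$. Together with Jensen's inequality this gives
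\[
\E Z_\pm\le\frac2n\,\E\max_{x\in T_B}\sum_i\xi_i|x_i|^2\le C\sqrt{\Gamma/n}\,\sqrt{2+\E Z_+} .
\]
Solving for $\E Z_+$ and substituting back yields $\E Z_\pm\le C(\sqrt{\Gamma/n}+\Gamma/n)$. By monotone convergence this also holds for $B=U(A)$.

The functions $y\mapsto\pm(w(y)|v|_y^2-1)$ are centred, are bounded by $K$ and have variance at most $K$. Applying~\eqref{eq:bousquet} to both signs proves the first claim. The second follows by integrating the tail.
\end{proof}

\begin{corollary}[Sample Complexity]\label{cor:samples}
In the setting of Theorem~\ref{thm:rip}, let $\delta,p\in(0,1)$. Then $\rip{A}{\delta}$ holds with probability at least $1-p$ if
\[
n\ge C\delta^{-2}\big((\ell+\ln K)\,Q+K\ln(2/p)\big).
\]
\end{corollary}
\begin{proof}
Take $t=\ln(2/p)$ in Theorem~\ref{thm:rip}.
\end{proof}

We state the error bound for an arbitrary reference element $v_0$, so that no minimizer has to exist. The main result is the case $v_0=\uM$, $v=\uMn$.

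\begin{theorem}[Empirical Projection Error]\label{thm:error}
Fix $u\in\cV$ and $v_0\in\cM$. Let $K$, $Q$ and $\Gamma$ be the constants of Theorem~\ref{thm:rip} for $A=\{v_0\}-\cM$. Let $\tilde K:=\max\{K,K(U(\{u-v_0\}))\}\in[1,\infty]$, with $\tilde K:=K$ if $u=v_0$. Suppose that $\varepsilon,p\in(0,1)$ and
\begin{equation}\label{eq:n}
n\ge C\varepsilon^{-2}\big(\Gamma+\min\{\tilde K\ln(2/p),\,K/p\}\big).
\end{equation}
Then, with probability at least $1-p$, every $v\in\cM$ with $\|u-v\|_n\le\|u-v_0\|_n$ satisfies
\[
\|u-v\|^2\le(1+\varepsilon)\|u-v_0\|^2 .
\]
\end{theorem}
\begin{proof}
Put $f:=u-v_0$ and $\delta:=\varepsilon/16$. Let $(\cdot,\cdot)$ and $(\cdot,\cdot)_n$ be the bilinear forms of $\|\cdot\|$ and $\|\cdot\|_n$, and define
\[
S:=\sup_{h\in U(A)}\big((f,h)-(f,h)_n\big).
\]
We first show that $S\le\delta\|f\|$ with probability at least $1-p/2$. The vectors $a_i:=\sqrt{w(y_i)}L_{y_i}f$ satisfy $\E|a_i|^2=\|f\|^2$. Symmetrization and Lemma~\ref{lem:rademacher}(a), applied to finite subsets as before, give
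\[
\E S\le2\sqrt{Q/n}\,\|f\| .
\]
Replacing $y_i$ by an independent copy changes $S$ by at most $\sqrt K(|a_i|+|a_i'|)/n$, where $a_i'$ is the corresponding copy of $a_i$. The Efron--Stein inequality~\cite[Theorem~3.1]{BLM} therefore gives $\operatorname{Var}S\le2K\|f\|^2/n$. By Chebyshev's inequality, with probability at least $1-p/2$,
\begin{equation}\label{eq:cheb}
S\le2\big(\sqrt{Q/n}+\sqrt{K/(pn)}\big)\|f\| .
\end{equation}
If $\tilde K<\infty$, we may instead use~\eqref{eq:bousquet} with $\varsigma^2=K\|f\|^2$, $b=2\tilde K\|f\|$ and $t=\ln(4/p)$. With probability at least $1-p/2$ this gives
\[
S\le\big(4\sqrt{Q/n}+\sqrt{2Kt/n}+4\tilde Kt/n\big)\|f\| .
\]
Under~\eqref{eq:n} one of these two bounds is at most $\delta\|f\|$.

By Corollary~\ref{cor:samples}, $\rip{A}{\delta}$ also holds with probability at least $1-p/2$. Assume that both events occur. Let $v$ be as in the statement and put $h:=v_0-v\in A$. Since $u-v=f+h$,
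\begin{equation}\label{eq:basic}
0\ge\|h\|_n^2+2(f,h)_n\ge(1-\delta)\|h\|^2+2(f,h)-2S\|h\| .
\end{equation}
We may assume that $x:=\|u-v\|\ge\|f\|$. Then $\|h\|\le2x$, and~\eqref{eq:basic} implies
\[
x^2-\|f\|^2=\|h\|^2+2(f,h)\le\delta\|h\|^2+2\delta\|f\|\|h\|\le8\delta x^2 .
\]
Hence $x^2\le(1-\varepsilon/2)^{-1}\|f\|^2\le(1+\varepsilon)\|f\|^2$.
\end{proof}

None of the three factors of $\varepsilon^{-2}Q\ln K$ can be reduced.

\begin{theorem}[Optimality]\label{thm:lower}
There is an absolute constant $n_0$ with the following property. For all integers $k,n\ge n_0$ and $m\ge1$ there is a problem with $\ell=1$, $w\equiv1$, $\tilde K\le k$ and $Q\le km$ in which, with probability at least $1/2$, every empirical best approximation satisfies
\[
\|u-\uMn\|^2\ge\Big(1+c\min\Big\{1,\sqrt{\tfrac{km\ln k}{n}}\Big\}\Big)\|u-\uM\|^2>0 .
\]
\end{theorem}
\begin{proof}
The construction is given in Appendix~\ref{app:lower}.
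\end{proof}

\begin{remark}[Convex Classes]
If $\cM$ is convex and $v_0=\uM$, then $(f,h)\ge0$. For $h\ne0$, inequality~\eqref{eq:basic} with $\delta=1/2$ gives $\|h\|\le4S$ and $\|u-v\|^2-\|f\|^2\le4S\|h\|\le16S^2$. By~\eqref{eq:cheb}, it then suffices that $n\ge C(\Gamma+\varepsilon^{-1}(Q+K/p))$.
\end{remark}

\begin{remark}[Comparison with Entropy Bounds]\label{rmk:entropy}
In Lemma~\ref{lem:rademacher}(b), the vectors $(|x_i|^2)_i$ and $(|x_i'|^2)_i$ have Euclidean distance at most $2R\|x-x'\|_\infty$. For $T=T_B$, Dudley's inequality therefore bounds the expectation by $CRJ$, where $J=J(U(A))$. So Theorem~\ref{thm:rip} also holds with $J^2$ in place of $\Gamma$, which is in essence the bound of~\cite{ACD}. Since $Q\le144J^2$, the same replacement is allowed in Theorem~\ref{thm:error}. The factor $1+\varepsilon$ is thus available under the smaller of the two conditions.

For instance, if $\nu(U(A),r)\le(3\sqrt K/r)^M$ for $r\le\sqrt K$, then $J^2\le3KM$, while~\cite{EST} requires $K^2M\ln(2K/\delta)$. For $\ell=1$, the quantity $\Gamma$ never exceeds $CJ^2\ln(eK)$, and it can be far smaller. For $\cV=\R^m$ with uniformly sampled coordinates, $\Gamma=m\ln(em)$, whereas $J^2$ is at least of order $m\ln^3m$, and the dimension count $KM$ is of order $m^2$.
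\end{remark}

\section{Examples}\label{sec:examples}

We now estimate $Q$ for the classical model classes. Two lemmas supply the upper and the lower bounds. For a matrix $X$, we write $\|X\|_q$ for the $\ell^q$-norm of its singular values.

\begin{lemma}\label{lem:schatten}
Let $X\mapsto v_X\in\cV$ be a linear map on a real subspace of $\mathbb{C}^{d\times d}$ with $\|v_X\|_{w,\infty}\le\beta\|X\|_1$. Let $1\le r\le d$ and $B\subseteq\{v_X:\|X\|_1\le\sqrt r,\ \|X\|_2\le1\}$. Then
\[
K(B)\le\beta^2r\qquad\text{and}\qquad Q(B)\le2e\beta^2r\ln(ed/r).
\]
\end{lemma}
\begin{proof}
The first bound is clear. Let $q':=2+2\ln(d/r)$ and let $q\in(1,2]$ be the conjugate exponent. Ball, Carlen and Lieb~\cite{BCL} proved that
\[
\tfrac12\big(\|X+Z\|_q^2+\|X-Z\|_q^2\big)\ge\|X\|_q^2+(q-1)\|Z\|_q^2 .
\]
Let $\lambda_X$ be a subgradient of $\|\cdot\|_q^2$ at $X$ and put $g(t):=\|X+tZ\|_q^2-\|X\|_q^2-t\lambda_X(Z)\ge0$. The inequality gives $g(t)\ge2g(t/2)+\frac12(q-1)t^2\|Z\|_q^2$, and by iteration $g(1)\ge(q-1)\|Z\|_q^2$. Along a martingale $X_t=\E[X\mid\cH_t]$ the linear terms have mean zero, so that
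\[
(q-1)\sum_t\E\|X_t-X_{t-1}\|_q^2\le\E\|X\|_q^2 .
\]
By H\"older's inequality, $\|Z\|_1\le d^{1/q'}\|Z\|_q$ for all $Z$, and $\|X\|_q\le\|X\|_1^{1-2/q'}\|X\|_2^{2/q'}\le r^{1/2-1/q'}$ for the matrices that represent $B$. Since $(q-1)^{-1}=q'-1$, we obtain
\[
Q(B)\le\beta^2r\,(d/r)^{2/q'}(q'-1)\le e\beta^2r\,(1+2\ln(d/r)).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sudakov}
Let $w\equiv1$ and $M\ge2$. Suppose that $v_1,\dots,v_M\in U(A)$ satisfy $|v_j|_y^2=k\one_{S_j}(y)$, where $\rho(S_j\triangle S_{j'})\ge1/k$ for $j\ne j'$. Then for all $n$
\[
\E\,\cE_{U(A)}\ge c\min\big\{1,\sqrt{k\ln(M)/n}\big\}.
\]
\end{lemma}
\begin{proof}
This is shown in Appendix~\ref{app:sudakov}.
\end{proof}

\subsection{Linear Spaces}
Let $\cV_m\subseteq\cV$ be a subspace of dimension $m$ and $K=K(U(\cV_m))$. Martingale increments are orthogonal with respect to $\|\cdot\|$, and $\|v\|_{w,\infty}^2\le K\|v\|^2$ on $\cV_m$. Together with Lemma~\ref{lem:Q} this shows that
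\[
Q(U(\cV_m))=K .
\]
For point evaluations and the optimal weight of~\cite{CM} one has $K=m$. Corollary~\ref{cor:samples} then returns the known optimal order $\delta^{-2}m\ln(2m/p)$. The general theory of~\cite{EST} gives the order $m^3\ln m$ here.

\subsection{Sets of sparse functions}
Let $\varphi_1,\dots,\varphi_N$ be real or complex orthonormal functions in $L^2(Y,\rho)$, observed through point values, with $\|\varphi_j\|_{w,\infty}\le\beta$. Denote by $\Sigma_s$ the set of sums $\sum_jx_j\varphi_j$ with at most $s$ nonzero coefficients.

\begin{theorem}\label{thm:sparse}
Let $1\le s\le N$ and $\delta,p\in(0,1)$. Then $\rip{\Sigma_s}{\delta}$ holds with probability at least $1-p$ if
\[
n\ge C\delta^{-2}\beta^2s\,\big(\ln(e\beta^2s)\ln(eN/s)+\ln(2/p)\big).
\]
The same is true for the larger set defined by $\|x\|_1\le\sqrt s\|x\|_2$. For the Walsh system with $N=2^a\ge4$, uniform sampling and $s\ge2$, put $n_*:=s\ln(s)\ln(eN/s)$. Then
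\[
c\sqrt{n_*/n}\le\E\,\cE_{U(\Sigma_s)}\le C\sqrt{n_*/n}\qquad\text{for all }n\ge n_* ,
\]
and $\E\,\cE_{U(\Sigma_s)}\ge c$ for $n<n_*$.
\end{theorem}
\begin{proof}
For the upper bounds, apply Lemma~\ref{lem:schatten} to $X=\operatorname{diag}(x)$ with $d=N$ and $r=s$. Then use Corollary~\ref{cor:samples} and Theorem~\ref{thm:rip} with $\ell\le2$.

The Walsh functions are the characters of $Y=\mathbb{F}_2^a$. Let $k=2^b$ be the largest power of two not exceeding $\min\{s,N/2\}$. If $S\subseteq Y$ is a subspace of codimension $b$, then $\one_S$ is the average of the $k$ characters that are trivial on $S$. Hence $\sqrt k\one_S\in U(\Sigma_s)$. Two distinct subspaces of equal dimension share at most half of their elements, so $\rho(S\triangle S')\ge1/k$. Counting graphs of linear maps $\mathbb{F}_2^{a-b}\to\mathbb{F}_2^b$ gives at least $2^{b(a-b)}$ such subspaces. Since $kb(a-b)\ge cn_*$, Lemma~\ref{lem:sudakov} proves the lower bounds.
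\end{proof}

Thus $\delta^{-5}\ln(2s/\delta)$ in~\eqref{eq:BIK} is replaced by $\delta^{-2}\ln(2s)$, and for the Walsh system this is the exact order. Since $\{\uM\}-\Sigma_s\subseteq\Sigma_{\min\{2s,N\}}$, Theorem~\ref{thm:error} applies with the same order of $\Gamma$.

\begin{remark}[Weighted Sparsity]
Let $\omega_j\ge\|\varphi_j\|_{w,\infty}$, and let $\cM_{\omega,s}$ consist of the sums with $\sum_{x_j\ne0}\omega_j^2\le s$, as in~\cite{RW,EST}. For a normalized element, $X=s^{-1/2}\operatorname{diag}(\omega_jx_j)$ satisfies $\|X\|_2\le\|X\|_1\le1$. Lemma~\ref{lem:schatten} applies with $r=1$ and $\beta^2=s$. Hence $\rip{\cM_{\omega,s}}{\delta}$ holds with probability at least $1-p$ if
\[
n\ge C\delta^{-2}s\big(\ln(es)\ln(eN)+\ln(2/p)\big).
\]
The corresponding bound in~\cite{EST} is of order $\delta^{-2}s^3\ln(N/\delta)$.
\end{remark}

\subsection{Matrices of rank \texorpdfstring{$r$}{r}}
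Let $\cV=\mathbb{C}^{d\times d}$ and $L_yX=\tr(W_y^*X)$. Assume that $\|X\|=\|X\|_2$ for all $X$ and that $\sqrt{w(y)}W_y$ has operator norm at most $\beta$. Denote by $\mathcal{T}_r$ the set of matrices of rank at most $r$.

The standard example is given by \emph{Pauli measurements}. Here $d=2^a\ge2$, the measure $\rho$ is uniform on $Y=\mathbb{F}_2^{2a}$, $w\equiv1$ and $W_y=\sqrt dP_y$, where the $P_y$ are the $a$-fold tensor products of the four Hermitian Pauli matrices. In this case $\beta^2=d$.

\begin{theorem}\label{thm:rank}
Let $1\le r\le d$ and $\delta,p\in(0,1)$. Then $\rip{\mathcal{T}_r}{\delta}$ holds with probability at least $1-p$ if
\[
n\ge C\delta^{-2}\beta^2r\,\big(\ln(e\beta^2r)\ln(ed/r)+\ln(2/p)\big).
\]
The same is true for the larger set defined by $\|X\|_1\le\sqrt r\|X\|_2$. For Pauli measurements, put $n_*:=rd\ln(d)\ln(ed/r)$. Then
\[
c\sqrt{n_*/n}\le\E\,\cE_{U(\mathcal{T}_r)}\le C\sqrt{n_*/n}\qquad\text{for all }n\ge n_* ,
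\]
and $\E\,\cE_{U(\mathcal{T}_r)}\ge c$ for $n<n_*$.
\end{theorem}
\begin{proof}
The upper bounds follow from Lemma~\ref{lem:schatten}, Corollary~\ref{cor:samples} and Theorem~\ref{thm:rip}.

For the lower bounds we use projections onto stabilizer codes. Recall that $\tr(P_yP_{y'})=d\,\one_{y=y'}$, that $P_yP_{y'}$ is a unimodular multiple of $P_{y+y'}$, and that $P_y$ and $P_{y'}$ commute exactly when $y$ and $y'$ are orthogonal for the standard symplectic form. Let $r'=2^{a-b}$ be the largest power of two not exceeding $\min\{r,d/2\}$, so that $1\le b\le a$. For an isotropic subspace $S\subseteq Y$ with basis $z_1,\dots,z_b$, the matrix
\[
\Pi_S:=\prod_{j=1}^b\frac{I+P_{z_j}}{2}=2^{-b}\sum_{y\in S}\pm P_y
\]
is an orthogonal projection of trace $r'$. Hence $\Pi_S/\sqrt{r'}\in U(\mathcal{T}_r)$ and $|\Pi_S/\sqrt{r'}|_y^2=k\one_S(y)$ with $k=r'd$. As before, distinct subspaces satisfy $\rho(S\triangle S')\ge\rho(S)=1/k$. Counting ordered bases shows that the number of isotropic subspaces of dimension $b$ is
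\[
\prod_{j=0}^{b-1}\frac{2^{2a-j}-2^j}{2^b-2^j}\ge\prod_{j=0}^{b-1}2^{2a-j-b}\ge2^{ab/2}.
\]
Since $kab\ge cn_*$, Lemma~\ref{lem:sudakov} completes the proof.
\end{proof}

\section{Dependence on the seminorm}\label{sec:seminorm}

Sobolev norms fit the setting of Section~\ref{sec:intro}, with $\ell$ equal to the number of observed derivatives. The framework of~\cite{EST} also admits seminorms $|\cdot|_y$ that are not Euclidean. These can be reduced to the case $\ell=1$ by passing from $v$ to the real function $y\mapsto|v|_y$. This map preserves $\|\cdot\|$, $\|\cdot\|_n$ and $\|\cdot\|_{w,\infty}$, and it does not increase $\|\cdot\|_{w,\infty}$-distances. Theorem~\ref{thm:rip} therefore holds for arbitrary seminorms if $Q$ is computed for the image of $U(A)$. By Remark~\ref{rmk:entropy} it also holds with $J(U(A))^2$ in place of $\Gamma$.

The proof of Theorem~\ref{thm:error} used an inner product. For bounded residuals we can do without one.

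\begin{corollary}
Let the seminorms $|\cdot|_y$ be arbitrary, let $J:=J(U(\{\uM\}-\cM))$, and let $\tilde K$ be as in Section~\ref{sec:intro}. If $\varepsilon,p\in(0,1)$ and $n\ge C\varepsilon^{-2}(J^2+\tilde K\ln(2/p))$, then $\|u-\uMn\|^2\le(1+\varepsilon)\|u-\uM\|^2$ with probability at least $1-p$.
\end{corollary}
\begin{proof}
Let $A:=\{\uM\}-\cM$ and $B:=U(\{u\}-\cM)$. We claim that $K(B)\le9\tilde K$ and $J(B)\le C(J+\tilde K^{1/2})$. This is clear if $u=\uM$. Otherwise, note that $\|u-\uM\|\le\|u-v\|$ and $\|\uM-v\|\le2\|u-v\|$ for all $v\in\cM$. So every element of $B$ has the form
\[
\alpha\,\frac{u-\uM}{\|u-\uM\|}+\alpha'h\qquad\text{with }\alpha\in[0,1],\ \alpha'\in[0,2],\ h\in U(A).
\]
This gives the bound for $K(B)$. Rounding $\alpha$ and $\alpha'$ gives $\nu(B,4r)\le(1+2\tilde K^{1/2}/r)^2\,\nu(U(A),r)$, and integration over $4r\le3\tilde K^{1/2}$ gives the bound for $J(B)$.

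Hence $\rip{\{u\}-\cM}{\delta}$ holds for $\delta=\varepsilon/3$ with probability at least $1-p$. On this event
\[
(1-\delta)\|u-\uMn\|^2\le\|u-\uMn\|_n^2\le\|u-\uM\|_n^2\le(1+\delta)\|u-\uM\|^2,
\]
and $(1+\delta)/(1-\delta)\le1+\varepsilon$.
\end{proof}

\section{Discussion}\label{sec:discussion}

The authors of~\cite{EST} expected that finer concentration arguments would close the polynomial gap between their general bound and the specialized ones. Section~\ref{sec:examples} confirms this for linear spaces, sparse functions and low-rank matrices with bounded measurements, down to the logarithms and the dependence on $\delta$. In each case the only input specific to the model class is a convexity inequality.

Our lower bounds concern worst cases and two particular systems. We do not claim that $Q\ln K$ is the right order for every class, and the sample complexity of the cyclic Fourier system is not determined here. For linear spaces and large $\ell$, matrix concentration gives a logarithmic dependence on $\ell$. We do not know whether $\ell+\ln K$ can be replaced by $\ln(e\ell K)$ in general. Finally, low-rank tensors observed through rank-one samples have the variation constant of the full tensor space~\cite{EST}. Our results do not remove this obstruction.

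\appendix

\section{Proof of Lemma~\ref{lem:rademacher}}\label{app:rademacher}

We work on $\Omega=\{-1,1\}^n$ with the uniform measure and write $Q=Q(T)$. In both parts, $X:\Omega\to T$ selects a maximizer of the sum in question.

For part~(a), let $\Delta_i:=\E[X\mid\xi_1,\dots,\xi_i]-\E[X\mid\xi_1,\dots,\xi_{i-1}]$. Since $\xi_i$ is centred and independent of the earlier signs,
\[
\E\,\xi_i\langle a_i,X_i\rangle=\E\,\xi_i\langle a_i,(\Delta_i)_i\rangle\le|a_i|\,\E\|\Delta_i\|_\infty .
\]
Summation and the Cauchy--Schwarz inequality prove~(a).

Part~(b) takes three steps. Lemma~\ref{lem:localize} builds partitions of $\Omega$ on whose cells every coordinate of $X$ is sub-Gaussian at the scale
\[
\sigma_k:=2^{-k}\sqrt K,\qquad k\ge0 .
\]
Lemma~\ref{lem:stopped} extends part~(a) to coefficients that become known at stopping times. In the last step we stop each coordinate when its magnitude becomes visible, and expand $|X_i|^2$ into affine terms from that time on.

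We identify a partition $\cG$ of $\Omega$ with the algebra it generates and write $H(\cG):=\sum_G\PP[G]\ln(1/\PP[G])$, where the sum runs over its cells.

\begin{lemma}\label{lem:localize}
There is a filtration $\cG_0\subseteq\cG_1\subseteq\cdots$ on $\Omega$ such that
\begin{equation}\label{eq:budget}
\sum_{k\ge0}\sigma_k^2H(\cG_k)\le\tfrac43Q
\end{equation}
and such that $m^k:=\E[X\mid\cG_k]$ satisfies, for all $i$, $k\ge0$ and $t\ge0$,
\begin{equation}\label{eq:tail}
\PP\big[\,|X_i-m_i^k|^2>4\sigma_k^2(3\ell+t)\ \big|\ \cG_k\big]\le e^{-t}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\cG_0$ be trivial. Then~\eqref{eq:tail} holds for $k=0$, because $|X_i-m_i^0|^2\le4K$.

To construct $\cG_k$, start from $\cG_{k-1}$. Suppose that a current cell $G$ has a nonempty proper subset $G'$ with
\begin{equation}\label{eq:split}
\big\|\E[X\mid G']-\E[X\mid G]\big\|_\infty^2\ge\sigma_k^2\ln(e/q),\qquad q:=\PP[G'\mid G].
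\end{equation}
Then replace $G$ by $G'$ and $G\setminus G'$. Repeat this as long as possible. The process ends because $\Omega$ is finite, and $\cG_k$ is the resulting partition.

One split raises the entropy of the partition by
\[
\PP[G]\Big(q\ln\frac1q+(1-q)\ln\frac1{1-q}\Big)\le\PP[G]\,q\ln(e/q).
\]
By~\eqref{eq:split}, it changes the conditional expectation of $X$ by an increment whose expected squared norm is at least $\sigma_k^2\,\PP[G]\,q\ln(e/q)$. The splits of all stages, taken one at a time, form a single finite filtration. The definition of $Q$ therefore gives
\[
\sum_{j\ge1}\sigma_j^2\big(H(\cG_j)-H(\cG_{j-1})\big)\le Q .
\]
Since $\sum_{k\ge j}\sigma_k^2=\frac43\sigma_j^2$ and $H(\cG_0)=0$, this proves~\eqref{eq:budget}.

Now let $k\ge1$, let $G$ be a cell of $\cG_k$, let $\theta\in\R^\ell$ be a unit vector and let $\lambda>0$. The set $G':=G\cap\{\langle\theta,X_i-m_i^k\rangle>\lambda\}$ is a proper subset of $G$, because $X_i-m_i^k$ has mean zero on $G$. If it is nonempty, the left-hand side of~\eqref{eq:split} exceeds $\lambda^2$. Since $G$ cannot be split, $\PP[G'\mid G]\le\exp(1-\lambda^2/\sigma_k^2)$.

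The unit sphere of $\R^\ell$ has a $\frac12$-net of at most $5^\ell$ points, and $|x|\le2\max_\theta\langle\theta,x\rangle$ with $\theta$ ranging over this net. A union bound gives
\[
\PP\big[|X_i-m_i^k|>2\lambda\mid G\big]\le5^\ell\exp(1-\lambda^2/\sigma_k^2)\le\exp(3\ell-\lambda^2/\sigma_k^2).
\]
The choice $\lambda^2=\sigma_k^2(3\ell+t)$ yields~\eqref{eq:tail}.
\end{proof}

Integrating~\eqref{eq:tail} bounds the conditional fourth moment by $16\sigma_k^4(9\ell^2+6\ell+2)$. Hence, for every finite stopping time $\tau$ of $(\cG_k)$,
\begin{equation}\label{eq:moment}
\E\big[|X_i-m_i^\tau|^4\mid\cG_\tau\big]\le(17\ell\sigma_\tau^2)^2 .
\end{equation}

\begin{lemma}\label{lem:stopped}
Let $\tau_1,\dots,\tau_n$ be finite stopping times of $(\cG_k)$. Let $Z_i=\langle a_i,X_i\rangle+c_i$, where $a_i\in\R^\ell$ and $c_i\in\R$ are $\cG_{\tau_i}$-measurable. Then
\[
\E\sum_i\xi_iZ_i\le\sqrt Q\,\bigg[\Big(\sum_i\E|a_i|^2\Big)^{1/2}+2\Big(\sum_i\E\frac{Z_i^2}{\sigma_{\tau_i}^2}\Big)^{1/2}\bigg].
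\]
\end{lemma}
\begin{proof}
We reveal the sign $\xi_i$ directly after the partition $\cG_{\tau_i}$. Formally, put $\xi_{k,i}:=\xi_i\one_{\{\tau_i=k\}}$, where $k$ runs up to the largest value of the stopping times, and order the pairs $(k,i)$ lexicographically. Let $\cH_{k,i}^-$ be generated by $\cG_k$ and all $\xi_{k',i'}$ with $(k',i')<(k,i)$. Let $\cH_{k,i}^+$ be generated by $\cH_{k,i}^-$ and $\xi_{k,i}$. In this order, these algebras form one filtration. Define
\[
\Delta_{k,i}:=\E[X\mid\cH_{k,i}^+]-\E[X\mid\cH_{k,i}^-],
\qquad
b_{k,i}:=\E[\xi_{k,i}\mid\cH_{k,i}^-].
\]
Then $\sum_{k,i}\E\|\Delta_{k,i}\|_\infty^2\le Q$, and $b_{k,i}$ vanishes outside $\{\tau_i=k\}$.

The variable $Z_{k,i}:=Z_i\one_{\{\tau_i=k\}}$ is affine in $X_i$ with $\cG_k$-measurable coefficients. Therefore
\[
\E[Z_{k,i}\mid\cH_{k,i}^+]=\E[Z_{k,i}\mid\cH_{k,i}^-]+\one_{\{\tau_i=k\}}\langle a_i,(\Delta_{k,i})_i\rangle .
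\]
Multiplying by $\xi_{k,i}$ and taking expectations gives
\[
\E[\xi_{k,i}Z_i]=\E\big[\xi_{k,i}\langle a_i,(\Delta_{k,i})_i\rangle\big]+\E[b_{k,i}Z_{k,i}].
\]
We sum over $(k,i)$ and apply the Cauchy--Schwarz inequality to both terms:
\begin{equation}\label{eq:cs}
\E\sum_i\xi_iZ_i\le\Big(Q\sum_i\E|a_i|^2\Big)^{1/2}+\Big(\sum_{k,i}\sigma_k^2\,\E b_{k,i}^2\Big)^{1/2}\Big(\sum_i\E\frac{Z_i^2}{\sigma_{\tau_i}^2}\Big)^{1/2}.
\end{equation}

It remains to bound the biases $b_{k,i}$. Fix $k$ and a cell $G$ of $\cG_k$. On $G$ the disjoint sets $I_0:=\{i:\tau_i<k\}$ and $I_1:=\{i:\tau_i=k\}$ are constant. List the coordinates so that $I_0$ comes first, then $I_1$ in increasing order, and then the rest. For $i\in I_1$, the restriction of $b_{k,i}$ to $G$ is the conditional mean of $\xi_i$ under $\PP[\,\cdot\mid G]$, given the signs that precede it in this list.

The relative entropy of $\PP[\,\cdot\mid G]$ with respect to $\PP$ equals $\ln(1/\PP[G])$. By the chain rule it is a sum of nonnegative terms, one for each coordinate in the list. By Pinsker's inequality, a sign with mean $b$ has relative entropy at least $b^2/2$ with respect to a uniform sign. Hence
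\[
\tfrac12\sum_{i\in I_1}\E[b_{k,i}^2\mid G]\le\ln(1/\PP[G]).
\]
Averaging over $G$ gives $\sum_i\E b_{k,i}^2\le2H(\cG_k)$. By~\eqref{eq:budget}, $\sum_{k,i}\sigma_k^2\,\E b_{k,i}^2\le\frac83Q\le4Q$. Inserting this into~\eqref{eq:cs} proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rademacher}(b)]
Put $\Lambda:=\ell+\ln K$ and $\mu_i:=1+\E|X_i|^2$, so that $\sum_i\mu_i\le n+R^2$. Define the bounded stopping times
\[
\kappa_i:=\min\big\{k\ge0:\ \ell\sigma_k^2\le\max\{1,|m_i^k|^2\}\big\}.
\]
Since $m_i^{\kappa_i}=\E[X_i\mid\cG_{\kappa_i}]$, Jensen's inequality gives
\begin{equation}\label{eq:early}
\ell\,\E\sigma_{\kappa_i}^2\le1+\E|m_i^{\kappa_i}|^2\le\mu_i .
\end{equation}

We claim that also
\begin{equation}\label{eq:late}
\E\big[|X_i|^4/\sigma_{\kappa_i}^2\big]\le200\Lambda\mu_i .
\end{equation}
This is the only place where the logarithm enters. On $\{\kappa_i=0\}$ we have $|X_i|^2\le\sigma_0^2$. For $k\ge1$ let $t_k:=\ln K+2k$ and
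\[
E_k:=\big\{|X_i-m_i^{k-1}|^2>4\sigma_{k-1}^2(3\ell+t_k)\big\}.
\]
By~\eqref{eq:tail}, $\PP[E_k]\le e^{-2k}/K$. On $\{\kappa_i=k\}$ the stopping rule failed at time $k-1$, so $|m_i^{k-1}|^2<\ell\sigma_{k-1}^2$ and $4^{k-1}<\ell K$. The second inequality implies $k\le1+\ln(\ell K)\le\Lambda$, and thus $t_k\le3\Lambda$. On $\{\kappa_i=k\}\setminus E_k$ we therefore have
\[
|X_i|^2\le2\ell\sigma_{k-1}^2+8\sigma_{k-1}^2(3\ell+t_k)\le50\Lambda\sigma_{k-1}^2=200\Lambda\sigma_k^2 .
\]
On $E_k$ we use $|X_i|^4/\sigma_k^2\le4^kK$. Altogether,
\[
\E\big[|X_i|^4/\sigma_{\kappa_i}^2\big]\le200\Lambda\,\E|X_i|^2+\sum_{k\ge1}(4/e^2)^k .
\]
The last sum is less than $2$, which proves~\eqref{eq:late}.

Now let $M_{i,-1}:=0$ and $M_{i,j}:=m_i^{\kappa_i+j}$ for $j\ge0$, and put $D_{i,j}:=|X_i-M_{i,j}|^2$. For $j\ge0$, inequalities~\eqref{eq:moment} and~\eqref{eq:early} give
\begin{equation}\label{eq:D}
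\E D_{i,j}\le17\cdot4^{-j}\mu_i
\qquad\text{and}\qquad
\E\big[D_{i,j}^2/\sigma_{\kappa_i+j}^2\big]\le289\,\ell\,4^{-j}\mu_i .
\end{equation}
In particular, we have the expansion
\[
|X_i|^2=\sum_{j\ge0}Z_{i,j}\quad\text{in }L^1(\Omega),\qquad Z_{i,j}:=D_{i,j-1}-D_{i,j}.
\]
The quadratic terms cancel in each difference:
\[
Z_{i,j}=\langle a_{i,j},X_i\rangle+|M_{i,j-1}|^2-|M_{i,j}|^2,
\qquad
a_{i,j}:=2(M_{i,j}-M_{i,j-1}).
\]
These coefficients are $\cG_{\kappa_i+j}$-measurable.

Since $a_{i,j}=2\,\E[X_i-M_{i,j-1}\mid\cG_{\kappa_i+j}]$, we have
\[
\E|a_{i,j}|^2\le4\,\E D_{i,j-1}\le C4^{-j}\mu_i ,
\]
by~\eqref{eq:D} for $j\ge1$ and by the definition of $\mu_i$ for $j=0$. Moreover, $Z_{i,j}^2\le D_{i,j-1}^2+D_{i,j}^2$. Using~\eqref{eq:late} for the term $D_{i,-1}^2=|X_i|^4$ and~\eqref{eq:D} for all others, we get
\[
\E\big[Z_{i,j}^2/\sigma_{\kappa_i+j}^2\big]\le C\Lambda4^{-j}\mu_i .
\]
For each fixed $j$ we apply Lemma~\ref{lem:stopped} with $\tau_i=\kappa_i+j$. Summing over $j$ yields
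\[
\E\sum_i\xi_i|X_i|^2\le C\sum_{j\ge0}2^{-j}\Big(\Lambda Q\sum_i\mu_i\Big)^{1/2}\le C\sqrt{\Lambda Q\,(n+R^2)} .\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

We use the reverse Chernoff bound of Klein and Young~\cite{KY}. If $\zeta$ is binomial with parameters $n$ and $q\le\frac12$, and if $0<\eta\le\frac12$ and $\eta^2qn\ge3$, then
\begin{equation}\label{eq:KY}
\PP[\zeta\le(1-\eta)qn]\ge\exp(-9\eta^2qn).
\end{equation}

Let $k_0:=\lceil8e^{27}\rceil$ and $n_0:=k_0\ln k_0$. It suffices to treat the case $k\ge k_0$ and $n\ge km\ln k$. Indeed, if $n<km\ln k$, decrease first $m$ and then $k$ in unit steps until $km\ln k\le n$. At that point $k\ge k_0$ and $km\ln k\ge n/2$, so the problem for the smaller parameters has the required properties.

Let $\rho$ be uniform on $Y=\{1,\dots,N\}$ with $N:=km$, and let $\cV=\R^Y$ with point evaluations. Put
\[
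\eta:=\frac13\sqrt{\frac{N\ln(k/8)}{n}}\le\frac13,
\qquad
\gamma:=\sqrt{1+\eta},
\qquad
v_S:=\gamma\sqrt k\,\one_S .
\]
We choose $u:=0$ and $\cM:=\{\one_Y\}\cup\{v_S:S\subseteq Y,\ |S|=m\}$. Since $\|v_S\|^2=1+\eta$, the best approximation is $\uM=\one_Y$, and $\|\uM\|=\|\uM\|_n=\|\uM\|_{w,\infty}=1$.

We first check the constants. The number $\|\one_Y-v_S\|^2=1+\gamma^2-2\gamma/\sqrt k$ does not depend on $S$ and is at least $\gamma^2$. Also $\|\one_Y-v_S\|_{w,\infty}\le\gamma\sqrt k$. Hence $\tilde K\le k$. The set $U(\{\uM\}-\cM)$ is a translate of $\{-\alpha\sqrt k\one_S:|S|=m\}$ for some $\alpha\in(0,1]$. The Euclidean norm of $\R^N$ dominates the maximum norm, and martingale increments are orthogonal for it. This gives $Q\le km$.

Call a point of $Y$ \emph{light} if it is sampled at most $(1-\eta)n/N$ times, and let $Z$ be the number of light points. By~\eqref{eq:KY} with $q=1/N$, each point is light with probability at least $8/k$. So $\E Z\ge8m$. Given that one point is sampled $j$ times, the count of another is binomial with $n-j$ trials, and its probability of being light is nondecreasing in $j$. The indicators of being light are therefore pairwise nonpositively correlated, and $\operatorname{Var}Z\le\E Z$. By Chebyshev's inequality,
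\[
\PP[Z<m]\le\frac{64}{49\,\E Z}<\frac12 .
\]
If $S$ consists of $m$ light points, then $\|v_S\|_n^2\le(1+\eta)(1-\eta)<1$. In this event $\one_Y$ is not an empirical minimizer, and so $\|u-\uMn\|^2=1+\eta$. Since $\ln(k/8)\ge\frac12\ln k$, the theorem follows.\qed

\section{Proof of Lemma~\ref{lem:sudakov}}\label{app:sudakov}

We use the Sudakov minoration for Bernoulli processes~\cite[Section~6.4]{Tal}. If $x^1,\dots,x^M\in[-1,1]^n$ have pairwise Euclidean distances at least $\alpha$, then
\begin{equation}\label{eq:sudakov}
\E\max_j\sum_i\xi_ix_i^j\ge c\min\big\{\alpha\sqrt{\ln M},\,\alpha^2\big\}.
\end{equation}

The empirical mean of $n+1$ samples is the average of its leave-one-out versions. Hence $\E\,\cE_{U(A)}$ is nonincreasing in $n$, and it suffices to treat $n\ge16k\ln M$.

By the Chernoff bound, a given set $S_j\triangle S_{j'}$ contains fewer than $n/(2k)$ samples with probability at most $e^{-n/(8k)}\le M^{-2}$. So with probability at least $1/2$, the vectors $x^j:=(\one_{S_j}(y_i))_{i=1}^n$ have pairwise distances at least $\alpha:=\sqrt{n/(2k)}\ge\sqrt{\ln M}$. On this event we apply~\eqref{eq:sudakov} conditionally on the samples. Outside it, the conditional expectation is nonnegative. Thus
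\[
\E\max_j\sum_i\xi_i\big(|v_j|_{y_i}^2-1\big)=k\,\E\max_j\sum_i\xi_ix_i^j\ge c\sqrt{kn\ln M}.
\]
The variables $|v_j|_{y_i}^2-1$ are centred. By the desymmetrization inequality~\cite[Lemma~11.4]{BLM}, the left-hand side is at most $2n\,\E\,\cE_{U(A)}$.\qed

\end{document}
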